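# Topological quantum field theories do not distinguish closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every field $k$ and every $n\ge 3$, we exhibit arbitrarily large families of closed aspherical $n$-manifolds with pairwise non-isomorphic fundamental groups on which every $n$-dimensional TQFT over $k$ takes a single value. The theories are not assumed to be semisimple, unitary or extended. In particular, there is no faithful $(2+1)$-dimensional TQFT. In characteristic zero this follows from a congruence theorem for the $SL_2(\mathbb Z)$-representation of an arbitrary 3-dimensional TQFT.

## 1. Introduction

An *$n$-dimensional TQFT* over a field $k$ is a symmetric monoidal functor $Z$ from the category of closed oriented $(n-1)$-manifolds and oriented bordisms to $k$-vector spaces [At]. It assigns a scalar to each closed oriented $n$-manifold.

Do these scalars, taken over all TQFTs, determine the manifold? In dimension 2 they do, and there is even a single faithful complex TQFT [GPT]. The existence of a faithful 3-dimensional TQFT is posed as an open problem in [DKNP]. We answer both questions negatively in dimension 3.

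### Previous results

In dimension 3, the best previous result is due to Funar [Fu]. He found non-homeomorphic torus bundles whose Turaev–Viro invariants agree for every spherical fusion category, and proved related results for Reshetikhin–Turaev invariants.

His proof rests on the congruence subgroup theorem for modular categories of Ng and Schauenburg [NS]; see also [Ba, DLN]. Modular categories account for the theories that extend to circles [BDSV, Li], but the axioms of a TQFT do not supply such an extension. Moreover, there are theories defined on a subcategory of the bordism category that do distinguish Funar's pairs [DKNP]. The null-vector obstruction to unitary theories in higher dimensions [FKN+, KT] is absent in dimension 3 [CFW].

In higher dimensions the following is known.

- Semisimple even-dimensional theories see only the stable diffeomorphism class [Re, RS].
- Theories satisfying a semisimplicity condition fail to detect homotopy type in dimensions at least 5 [No].
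- With no semisimplicity hypothesis, TQFTs fail to detect homotopy spheres of dimension $4j-1\ge7$ that bound parallelizable manifolds [GR].

To my knowledge, no pair of distinct closed 3-manifolds was known to be indistinguishable by all TQFTs.

### New results

Write $\Gamma=SL_2(\mathbb Z)$, let $\Gamma(m)$ be the kernel of reduction modulo $m$, and put

$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad l(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad T=u(1).$$

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. For $A\in\Gamma$, let

$$M_A=\mathbb T\times[0,1]\,/\,(x,1)\sim(Ax,0).$$

Call $A,B\in\Gamma$ *locally conjugate* if they are conjugate in $SL_2(\mathbb Z/m)$ for every $m\geq 1$.

**Theorem A.** *Let $A,B\in\Gamma$ be locally conjugate, and let $Z$ be any 3-dimensional TQFT over a field $k$. If $k$ has characteristic $p>0$, assume that $\operatorname{tr}A\equiv2\pmod p$. Then $Z(M_A)=Z(M_B)$.*

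For example, the matrices

$$\begin{pmatrix}1&1\\100&101\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&25\\4&101\end{pmatrix}$$

give torus bundles that are not homotopy equivalent, and no complex TQFT distinguishes them.

**Corollary B.** *Let $k$ be any field, $n\ge3$ and $r\ge1$. There are $2^r$ closed connected oriented aspherical $n$-manifolds, with pairwise non-isomorphic fundamental groups, on which each $n$-dimensional TQFT over $k$ is constant. In particular, no $n$-dimensional TQFT over $k$ is faithful.*

A 3-dimensional TQFT gives a representation $\rho$ of $\Gamma$ on $V=Z(\mathbb T)$ through mapping cylinders. Put $d=\dim V$, which is finite, and

$$\chi(A)=\operatorname{tr}\rho(A)=Z(M_A).$$

**Theorem C.** *Let $Z$ be any 3-dimensional TQFT over a field $k$ of characteristic zero. Then $\rho(T)^N$ is unipotent for some $N\ge1$. For any such $N$:*

1. *For each conjugacy class $\mathfrak c$ of $SL_2(\mathbb Z/N)$ there is a polynomial $P_{\mathfrak c}\in k[x]$ of degree less than $d$ such that $Z(M_A)=P_{\mathfrak c}(\operatorname{tr}A)$ whenever $A\bmod N$ lies in $\mathfrak c$.*
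2. *If $\rho(T)^N=1$, then $\Gamma(N)$ acts trivially on every composition factor of $\rho$.*

*In particular, if $k=\mathbb C$ and $\rho$ is unitary, then $\rho(T)$ has finite order $N$ and $\Gamma(N)\subset\ker\rho$.*

### Method

One step (Lemma 3.2) can be phrased in terms of the compact closed structure on spans studied by Stay [Sta]. Its cups and caps are diagonals, so the trace of a span $X\leftarrow S\to X$ is the equalizer of its two legs. The phrasing involves only this 1-categorical part of his construction.

First cohomology turns bordisms between tori into spans. The mapping cylinder of $A$ becomes the graph of an automorphism, whose trace is zero when $A$ is hyperbolic. For $A$ in a deep congruence subgroup, we use surgery to replace this graph by a span with nonzero trace, without changing $Z$ modulo a given prime above $p$.

The nonzero trace gives a second way to cut the closed manifold open, and hence a second expression for its invariant as the trace of an operator. The congruence $\operatorname{tr}U^p\equiv(\operatorname{tr}U)^p$ for that operator yields

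$$\chi(D^{-1}AD)\equiv\chi(A)^p,\qquad D=\operatorname{diag}(p,1).$$

The congruence subgroup property of $SL_2(\mathbb Z[1/p])$ then applies.

Several ingredients have precedents. Gilmer [Gi] applied the trace congruence to quantum invariants of cyclic covers. Equivalence under $1/N$ surgeries was studied by Lackenby [La]. Deducing congruence from invariance under $D$ is an idea of Serre, which is also used in [CDT].

We quote three substantial results.

- **(E1)** Every finite-index subgroup of $SL_2(\mathbb Z[1/p])$ contains the kernel of reduction modulo some integer prime to $p$ (Mennicke [Me]; see also [Se]).
- **(E2)** If $4\mid m$, then $H_2(SL_2(\mathbb Z/m);\mathbb Z)\cong\mathbb Z/2$ (Beyl [Be]).
- **(E3)** The mapping class group of a compact connected oriented surface of genus at least 3, fixing the boundary pointwise, is perfect (Powell and Harer; see [Ko]).

## 2. General properties of a 3-dimensional TQFT

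Fix $Z$ over $k$ and a basis of $V$. The bordism category is compact closed. Hence state spaces are finite-dimensional, gluing boundary components corresponds to contracting tensors, and closing up a bordism $W:\Sigma\to\Sigma$ gives the scalar $\operatorname{tr}Z(W)$. Covering spaces carry the lifted orientation and may be disconnected.

We will use three standard facts about a finitely generated subring $R$ of a field: it is noetherian, its residue fields at maximal ideals are finite, and the intersection of its maximal ideals is zero.

A *graph manifold* is a compact oriented 3-manifold that can be cut along disjoint tori into pieces $F\times S^1$, where each $F$ is a compact connected orientable surface with nonempty boundary. The tori need not be incompressible.

This class is closed under Dehn filling. It is also closed under finite covers, because a connected finite cover of $F\times S^1$ is a principal circle bundle over a surface with nonempty boundary, and is therefore a product.

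Call a subring $R\subset k$ *admissible* if it is finitely generated and contains all matrix entries of $Z(X)$ for every graph manifold $X$, regarded in any way as a bordism between disjoint unions of copies of $\mathbb T$. For such a ring, $\rho(\Gamma)\subset GL_d(R)$.

**Lemma 2.1.** *An admissible ring exists.*

*Proof.* Let $P$ be a pair of pants, and fix boundary parametrizations of $D^2\times S^1$ and $P\times S^1$. Let $R$ be generated by the entries of:

- $\rho(T^{\pm1})$ and $\rho(w^{\pm1})$;
- $Z(D^2\times S^1)\in V$ and $Z(P\times S^1)\in V^{\otimes3}$;
- the pairing $V\otimes V\to k$ given by $\mathbb T\times[0,1]$, with one end parametrized by a reflection.

Every graph manifold can be cut into copies of $D^2\times S^1$ and $P\times S^1$. The mapping class group of $\mathbb T$ is $\Gamma=\langle T,w\rangle$. So reparametrizing a boundary torus, gluing two boundary tori, and changing an outgoing torus to an incoming one are all effected by $\rho$ and the pairing. These operations preserve tensors with entries in $R$. ∎

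For a closed oriented 3-manifold $M$ and $\alpha\in H^1(M;\mathbb Z)$, let $M_n(\alpha)$ be the principal $\mathbb Z/n$-bundle classified by $\alpha\bmod n$.

**Lemma 2.2.**

*(a) If $\operatorname{char}k=p$, then $Z(M_p(\alpha))=Z(M)^p$.*

*(b) Suppose that $\operatorname{char}k=0$ and $M$ is a graph manifold. Let $R$ be admissible, and let $\mathfrak m\subset R$ be a maximal ideal of residue characteristic $p$. Then $Z(M_p(\alpha))\equiv Z(M)^p\pmod{\mathfrak m}$.*

*Proof.* Represent $\alpha$ by a smooth map $M\to S^1$. Cutting along a regular level surface $\Sigma$ gives a bordism $W:\Sigma\to\Sigma$. The manifold $M_n(\alpha)$ consists of $n$ copies of $W$ glued cyclically. With $U=Z(W)$, we get

$$a_n:=Z(M_n(\alpha))=\operatorname{tr}U^n\qquad(n\ge1).$$

In characteristic $p$ we have $\operatorname{tr}U^p=(\operatorname{tr}U)^p$, which proves (a).

In (b), the matrix $U$ need not be defined over $R$. However, every $a_n$ lies in $R$, because $M_n(\alpha)$ is a graph manifold. Let $z_1,\dots,z_r\in\bar k$ be the distinct nonzero eigenvalues of $U$, with multiplicities $m_i$. Then

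$$a_{n+j}=\sum_i (m_iz_i^n)\,z_i^j\qquad(0\le j<r).$$

Invert the Vandermonde matrix and divide by $m_i$. This gives constants $c_{ij}\in\bar k$ such that $z_i^n\in\sum_jRc_{ij}$ for all $n\ge1$. Since $R$ is noetherian, $R[z_i]$ is a finite $R$-module.

Thus $R'=R[z_1,\dots,z_r]$ is integral over $R$. The multinomial theorem gives $a_p-a_1^p\in pR'$. Some prime of $R'$ lies over $\mathfrak m$, so $pR'\cap R\subset\mathfrak m$. ∎

Consider a framed link in a closed manifold $M$, with exterior $X$, meridians $\mu_i$ and longitudes $\lambda_i$. A *level-$N$ surgery* fills $X$ along slopes $\mu_i+b_i\lambda_i$, where every $b_i$ is divisible by $N$. Any framing is allowed.

**Lemma 2.3.** *Let $M'$ be obtained from $M$ by a level-$N$ surgery with exterior $X$.*

*(a) If $\rho(T)^N=1$, then $Z(M')=Z(M)$.*

*(b) Suppose that $X$ is a graph manifold, $\mathfrak m$ is an ideal of an admissible ring, and $\rho(T)^N\equiv1\pmod{\mathfrak m}$. Then $Z(M')\equiv Z(M)\pmod{\mathfrak m}$.*

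*Proof.* Regard $Z(X)$ as a functional on $V^{\otimes r}$, and let $v_i\in V$ be the vectors of the original solid tori. Then

$$Z(M)=Z(X)\Big(\bigotimes_iv_i\Big),\qquad Z(M')=Z(X)\Big(\bigotimes_i\rho(t_i)^{b_i}v_i\Big),$$

where $t_i$ is a Dehn twist about $\lambda_i$. Each $t_i$ is conjugate in $\Gamma$ to $T^{\pm1}$. Both claims follow, since in (b) all these tensors have entries in the admissible ring. ∎

The next lemma adapts a known argument about Dehn twists; compare [Br, Bu].

**Lemma 2.4.** *Some positive power of $\rho(T)$ is unipotent. In positive characteristic, $\rho(T)$ has finite order.*

*Proof.* Represent $T$ by a Dehn twist about a curve $c\subset\mathbb T$. Attach three 1-handles to $\mathbb T\times[0,1]$ inside a disc of $\mathbb T\times\{1\}$ that misses the support of the twist. This gives a bordism $J:\mathbb T\to\Sigma$, with $\Sigma$ of genus 4.

Attaching cancelling 2-handles gives a left inverse of $J$, so $Z(J)$ is injective. The twist extends over $J$, so $Z(J)$ intertwines $\rho(T)$ with $Z(t)$, where $t$ is the corresponding twist of $\Sigma$. It therefore suffices to show that the eigenvalues of $Z(t)$ are roots of unity.

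The complement in $\Sigma$ of an open annulus about $c$ is connected and has genus 3. Its mapping class group is perfect by (E3). The image $H$ of this group in the mapping class group of $\Sigma$ contains $t$ and commutes with $t$.

So $H$ preserves each generalized eigenspace $E_z$ of $Z(t)$ over $\bar k$. Being perfect, it acts there with determinant 1. Hence $z^{\dim E_z}=1$. The last assertion follows because unipotent matrices have finite order in positive characteristic. ∎

## 3. Making a mod $p$ class integral

Let $p$ be a prime, $N\ge1$ and $L=pN$. Say that $\alpha\in H^1(M;\mathbb Z/p)$ *becomes integral* under a level-$L$ surgery $M'$, with exterior $X$, if there is $\alpha'\in H^1(M';\mathbb Z)$ with

$$\alpha'|_X\equiv\alpha|_X\pmod p.$$

**Lemma 3.1.** *In this situation, let $\widetilde M\to M$ be the $p$-fold cover classified by $\alpha$. Then $M'_p(\alpha')$ is obtained from $\widetilde M$ by a level-$N$ surgery whose exterior is a $p$-fold cover of $X$.*

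*Proof.* The two covers agree over $X$. Consider a component $K$ of the link, with surgery slope $\mu+b\lambda$, where $pN\mid b$.

If $\alpha(K)=0$, then $K$ has $p$ lifts. On each of them the new meridian is $\tilde\mu+b\tilde\lambda$.

If $\alpha(K)\ne0$, the preimage of $K$ is connected. It has a meridian $\tilde\mu$ and a longitude $\tilde\lambda$ mapping to $\mu$ and $p\lambda$. The new meridian is $\tilde\mu+(b/p)\tilde\lambda$.

In both cases the coefficient of $\tilde\lambda$ is divisible by $N$. ∎

From now on $D=\operatorname{diag}(p,1)$. For $A\in\Gamma(p)$ we have $D^{-1}AD\in\Gamma$, and $(x,t)\mapsto(Dx,t)$ defines an orientation-preserving cover

$$M_{D^{-1}AD}\longrightarrow M_A. \tag{3.1}$$

The matrix $D^{-1}AD$ fixes the point $e_1/p\in\mathbb T$. So (3.1) is a regular $\mathbb Z/p$-cover, with deck group generated by translation by $e_1/p$. Let $\alpha_A\in H^1(M_A;\mathbb Z/p)$ be its class.

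We write a class on $\mathbb T$ as the pair of its values on $e_1,e_2$. The restriction of $\alpha_A$ to the fibre $\mathbb T\times\{0\}$ is then $(1,0)$. Let $\theta\in H^1(M_A;\mathbb Z)$ be the class of the fibration. Recall that

$$H_1(M_A;\mathbb Z)\cong\mathbb Z^2/(A-1)\mathbb Z^2\ \oplus\ \mathbb Z, \tag{3.2}$$

with $\theta$ the projection to the last summand.

**Lemma 3.2.** *If $A\in\Gamma(L^2)$, then $\alpha_A$ becomes integral under a level-$L$ surgery whose exterior is a graph manifold.*

*Proof.* Let $\Lambda\subset\mathbb Q$ be the ring of fractions with denominator in $1+L\mathbb Z$. A bordism $W$ from $\mathbb T$ to $\mathbb T$ gives a span

$$\Lambda^2\longleftarrow H^1(W;\Lambda)\longrightarrow\Lambda^2.$$

By Mayer–Vietoris, classes that agree on a gluing torus extend over the glued manifold. In particular, every element of the trace of the span, that is, of the equalizer of its legs, comes from a class on the closed-up manifold.

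*Step 1: the span of one surgery.* Let $K$ be a straight curve of class $e_1$ in $\mathbb T\times\{1/2\}\subset\mathbb T\times[0,1]$. Its exterior is $P\times S^1$, where $P$ is a pair of pants. Let $\lambda_0$ be the longitude lying in the level torus. For a suitable orientation of the meridian $\mu$, the homology of the exterior is free on $e_1^{\rm bot},e_2^{\rm bot},\mu$, and

$$e_1^{\rm top}=e_1^{\rm bot}=\lambda_0,\qquad e_2^{\rm top}=e_2^{\rm bot}+\mu.$$

Choose $j\in\mathbb Z$ and $\varepsilon=\pm1$. Use the framing $\lambda=\lambda_0+j\mu$, and fill along

$$\mu+\varepsilon L\lambda=q\mu+\varepsilon L\lambda_0,\qquad q=1+\varepsilon Lj.$$

Since $q$ is a unit of $\Lambda$, each class $(x,y)\in\Lambda^2$ on the bottom torus extends uniquely over the filled manifold. Its value on $\mu$ is $-\varepsilon Lx/q$. The span is therefore the graph of

$$(x,y)\longmapsto(x,\ y-\varepsilon Lx/q).$$

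The numbers $\pm L/q$, for $q\in1+L\mathbb Z$, generate the additive group $L\Lambda$. By stacking such surgeries, and by exchanging the roles of $e_1$ and $e_2$, we realize every composite of the maps

$$(x,y)\mapsto(x,\,y+tx),\qquad(x,y)\mapsto(x+ty,\,y),\qquad t\in L\Lambda.$$

*Step 2: a nonzero element of the trace.* Let $(a,b)$ be the first row of $A$. The sequence

$$(1,0)\longmapsto(1,L)\longmapsto(a,L)\longmapsto(a,b)$$

uses three such maps, with parameters $L$, $(a-1)/L$ and $(b-L)/a$. All three lie in $L\Lambda$, because $A\in\Gamma(L^2)$.

The gluing $(x,1)\sim(Ax,0)$ identifies the bottom class $(1,0)$ with the top class $(a,b)$. Closing up therefore gives a level-$L$ surgery $M'$ of $M_A$, together with a class in $H^1(M';\Lambda)$ that restricts to $(1,0)$ on the bottom fibre. The link consists of straight curves in distinct fibres, so its exterior $X$ is a graph manifold.

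*Step 3: comparison with $\alpha_A$.* Multiply this class by an element of $1+L\mathbb Z$ to obtain an integral class $\beta$. It is still $(1,0)$ modulo $p$ on the fibre.

Since $\beta$ kills the surgery slopes, $\beta(\mu_i)=\pm L\beta(\lambda_i)\equiv0\pmod p$. Hence $\beta|_X\bmod p$ extends over $M_A$. By (3.2), the extension differs from $\alpha_A$ by a multiple of $\theta\bmod p$.

The class $\theta$ vanishes on every $\mu_i$ and $\lambda_i$, so $\theta|_X$ extends to an integral class on $M'$. Adding a suitable multiple of this class to $\beta$ gives the required $\alpha'$. ∎

In positive characteristic we need a weaker hypothesis on $A$, but we can allow arbitrary links.

**Lemma 3.3.** *Let $M$ be closed, connected and oriented, and let $\varphi:H_1(M;\mathbb Z)\to\mathbb Z/L$ be surjective. Then $\varphi\bmod p$ becomes integral under a level-$L$ surgery.*

*Proof.* By Poincaré duality, $\varphi$ is intersection modulo $L$ with an integral 2-chain $C$ satisfying $\partial C=Lz$ for some 1-cycle $z$.

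The set $\varphi^{-1}(1)$ generates $H_1(M;\mathbb Z)$. So $z$ is homologous to an oriented link $\sum K_i$ with $\varphi(K_i)=\pm1$. After adding $L$ times a 2-chain to $C$, we may assume $\partial C=L\sum K_i$.

On the exterior $X$ of this link, intersection with $C$ is an integral class $\varphi'$ lifting $\varphi|_X$. With suitable orientations, $\varphi'(\mu_i)=L$.

A change of framing changes $\varphi'(\lambda_i)$ by an arbitrary multiple of $L$. We can therefore arrange that $\varphi'(\lambda_i)=\varepsilon_i\in\{\pm1\}$. Then $\varphi'(\mu_i-\varepsilon_iL\lambda_i)=0$, so $\varphi'$ extends over the filling along these slopes. ∎

## 4. The Frobenius identity

**Proposition 4.1.**

*(a) Suppose that $\operatorname{char}k=0$. Let $R$ be admissible, and let $\mathfrak m\subset R$ be a maximal ideal of residue characteristic $p$. There is a positive multiple $m$ of $p$ such that*

$$\chi(D^{-1}AD)\equiv\chi(A)^p\pmod{\mathfrak m}\qquad\text{for all }A\in\Gamma(m).$$

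*(b) Suppose that $\operatorname{char}k=p$. There is $c\ge1$ such that*

$$\chi(D^{-1}AD)=\chi(A)^p\qquad\text{for all }A\in\Gamma(p^c).$$

*Proof.* (a) Let $N$ be the order of $\rho(T)$ in the finite group $GL_d(R/\mathfrak m)$. Put $L=pN$ and $m=L^2$. For $A\in\Gamma(m)$, take $M'$ and $\alpha'$ from Lemma 3.2. The exterior, its $p$-fold cover and $M'$ are all graph manifolds. Modulo $\mathfrak m$ we have

$$Z(M_{D^{-1}AD})\equiv Z(M'_p(\alpha'))\equiv Z(M')^p\equiv Z(M_A)^p. \tag{4.1}$$

The first step uses (3.1) and Lemmas 3.1 and 2.3(b). The second is Lemma 2.2(b). The third is Lemma 2.3(b).

(b) By Lemma 2.4, $\rho(T)$ has some finite order $N$. Write $L=pN=p^cN_0$ with $p\nmid N_0$, and let $A\in\Gamma(p^c)$.

By (3.2), $\alpha_A$ lifts to a surjection $H_1(M_A;\mathbb Z)\to\mathbb Z/p^c$: use the first coordinate modulo $p^c$ on the fibre, and any lift on the last summand. Together with $\theta\bmod N_0$, this gives a surjection onto $\mathbb Z/L$ that reduces to $\alpha_A$.

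Lemma 3.3 now supplies $M'$ and $\alpha'$. The three steps of (4.1) hold as equalities in $k$, by Lemmas 3.1, 2.3(a) and 2.2(a). ∎

## 5. From the Frobenius identity to congruence subgroups

This section is purely group-theoretic. The first lemma is known. Part (a) is a form of Wohlfahrt's theorem [Wo], and an argument like (b) appears in [CDT].

**Lemma 5.1.**

*(a) If a normal subgroup $\Delta$ of $\Gamma$ contains $T^N$ and some $\Gamma(n)$, then it contains $\Gamma(N)$.*

*(b) If $12\mid m$, then $\Gamma(2m)\subset[\Gamma,\Gamma(m)]$.*

*Proof.* (a) We may assume $N\mid n$ and work in $SL_2(\mathbb Z/n)=\prod_\ell SL_2(\mathbb Z/\ell^{e_\ell})$. Each primary component of $T^N$ is a power of $T^N$, so we can treat one factor at a time. In that factor, the image of $\Delta$ contains $u(x)$ and $l(x)$ for all multiples $x$ of $N$.

If $\ell\nmid N$, these matrices generate the factor. If $\ell\mid N$, a matrix congruent to 1 modulo $N$ can be written as

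$$l(y)\operatorname{diag}(a,a^{-1})\,u(x),\qquad x\equiv y\equiv0,\quad a\equiv1\pmod N.$$

Also $\operatorname{diag}(a,a^{-1})=u(a)\,l(-a^{-1})\,u(a)\,w^{-1}$. Modulo the image of $\Delta$, this equals $u(1)l(-1)u(1)w^{-1}=1$.

(b) The abelianization $\Gamma\to\mathbb Z/12$ factors through $SL_2(\mathbb Z/12)$, so $\Gamma(m)\subset[\Gamma,\Gamma]$. The five-term exact sequence therefore gives a surjection

$$H_2(SL_2(\mathbb Z/m);\mathbb Z)\longrightarrow\Gamma(m)/[\Gamma,\Gamma(m)].$$

By (E2), the target has order at most 2.

The map $1+mX\mapsto X\bmod2$ is a $\Gamma$-equivariant homomorphism $\Gamma(m)\to\mathfrak{sl}_2(\mathbb F_2)$. The three nonzero nilpotent matrices form a basis of $\mathfrak{sl}_2(\mathbb F_2)$, and conjugation permutes them. Summing coordinates in this basis gives a $\Gamma$-invariant homomorphism $\Gamma(m)\to\mathbb Z/2$.

This homomorphism is nonzero on $T^m$, so its kernel is exactly $[\Gamma,\Gamma(m)]$. It vanishes on $\Gamma(2m)$. ∎

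**Proposition 5.2.** *Let $\Delta$ be a normal subgroup of finite index in $\Gamma$, and put $\Delta_b=\Delta\cap\Gamma(p^b)$. If $D^{-1}\Delta_bD\subset\Delta$ for all large $b$, then $\Delta$ contains a principal congruence subgroup.*

*Proof.* For each $g\in GL_2(\mathbb Z[1/p])$ there is $e\geq 0$ such that

$$g\,\Gamma(p^{b+e})\,g^{-1}\subset\Gamma(p^b)\qquad\text{for all }b\ge0. \tag{5.1}$$

Call $g$ *good* if $g\Delta_bg^{-1}\subset\Delta$ for all large $b$. By (5.1), products of good elements are good.

Scalars, elements of $\Gamma$, and $D^{-1}$ are good. Hence so is $D=p\,wD^{-1}w^{-1}$. It follows that the matrices $u(\pm p^{-j})=D^{-j}T^{\pm1}D^j$ and their conjugates by $w$ are good. These generate $G=SL_2(\mathbb Z[1/p])$, because $\mathbb Z[1/p]$ is Euclidean. So every element of $G$ is good.

The images of the groups $\Gamma(p^b)$ in the finite group $\Gamma/\Delta$ decrease with $b$. They equal a fixed subgroup $Q$ for all $b\ge b_0$. For $g\in G$, define

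$$c_g:Q\to Q,\qquad c_g(x\Delta)=gxg^{-1}\Delta,$$

using a representative $x\in\Gamma(p^b)$ with $b$ sufficiently large.

By (5.1) and goodness, $c_g$ is a well-defined homomorphism, independent of large $b$. We have $c_{gh}=c_gc_h$ and $c_1=\mathrm{id}$. So $G$ acts on the finite group $Q$, extending the conjugation action of $\Gamma$.

By (E1), some $\Gamma(n)$ with $p\nmid n$ acts trivially. Its image $Q'$ in $\Gamma/\Delta$ therefore commutes with $Q$. The Chinese remainder theorem gives $\Gamma=\Gamma(n)\Gamma(p^{b_0})$, so $\Gamma/\Delta=Q'Q$. Hence $Q'\cap Q$ is central in $\Gamma/\Delta$.

Put $m=12np^{b_0}$. The image of $\Gamma(m)$ lies in $Q'\cap Q$, so $[\Gamma,\Gamma(m)]\subset\Delta$. By Lemma 5.1(b), $\Gamma(2m)\subset\Delta$. ∎

**Proposition 5.3.** *Let $\sigma$ be a finite-dimensional representation of $\Gamma$ over a finite field of characteristic $p$, with trace function $\psi$. Suppose that $p\mid m$ and*

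$$\psi(D^{-1}gD)=\psi(g)^p\qquad\text{for all }g\in\Gamma(m).$$

*Then there are $j\ge0$ and a positive multiple $n$ of $mp^j$ such that*

$$\psi(gh)=\psi(g)\qquad\text{for all }g\in\Gamma(mp^j),\ h\in\Gamma(n).$$

*Proof.* The image of $\sigma$ is finite. After replacing $m$ by some $mp^j$, we may therefore assume that $\sigma(\Gamma(m))=\sigma(\Gamma(mp))$. Define

$$\Delta=\{h\in\Gamma(m):\ \psi(gh)=\psi(g)\text{ for all }g\in\Gamma(m)\}.$$

This is a subgroup. It is normal in $\Gamma$ because $\psi$ is a class function. It has finite index because it contains $\Gamma(m)\cap\ker\sigma$.

Let $h\in\Delta\cap\Gamma(mp)$ and $g\in\Gamma(m)$. Choose $g_1\in\Gamma(mp)$ with $\sigma(g_1)=\sigma(g)$, and put $g_2=Dg_1D^{-1}$. Both $g_2$ and $D^{-1}hD$ lie in $\Gamma(m)$, and

$$\psi(g\,D^{-1}hD)=\psi(D^{-1}g_2hD)=\psi(g_2h)^p=\psi(g_2)^p=\psi(g_1)=\psi(g).$$

Thus $D^{-1}hD\in\Delta$. For large $b$ we have $\Delta\cap\Gamma(p^b)\subset\Gamma(mp)$, so Proposition 5.2 applies to $\Delta$. ∎

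## 6. Proofs of Theorems C and A

**Proof of Theorem C.** Lemma 2.4 gives the existence of $N$. We may assume $d\ge1$. By Lemma 2.1, there is an admissible ring $R$ containing $1/(N\cdot d!)$.

Let $\mathfrak m$ be any maximal ideal of $R$, with residue field $F$ of characteristic $p$. Then $p>d$ and $p\nmid N$. Let $\sigma$ and $\psi$ be the reductions of $\rho$ and $\chi$ modulo $\mathfrak m$. Since $(\sigma(T)^N-1)^d=0$, we have $\sigma(T)^{Np}=1$.

By Propositions 4.1(a) and 5.3, with $g=1$, there is $n$ such that $\psi(h)=d$ for all $h\in\Gamma(n)$. Apply this to all powers of $h$. Since $p>d$, Newton's identities show that $\sigma(h)$ has characteristic polynomial $(x-1)^d$.

So $\sigma(\Gamma(n))$ is a normal $p$-subgroup of the finite group $\sigma(\Gamma)$. It therefore acts trivially on every composition factor of $\sigma$ over $\bar F$.

Let $\Delta$ be the kernel of the direct sum of these factors. It contains $\Gamma(n)$ and $T^{Np}$, so it contains $\Gamma(Np)$ by Lemma 5.1(a). The composition factors are thus irreducible representations of

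$$SL_2(\mathbb Z/N)\times SL_2(\mathbb F_p).$$

The irreducible representations of $SL_2(\mathbb F_p)$ over $\bar F$ are the symmetric powers $\operatorname{Sym}^j(\bar F^2)$ with $0\le j<p$. Each composition factor therefore has the form $\tau\boxtimes\operatorname{Sym}^j$, with $j<d$ for dimension reasons. The trace of $A$ on $\operatorname{Sym}^j$ is a polynomial of degree $j$ in $\operatorname{tr}A$. We have proved:

> $(*)$ On the matrices reducing into a fixed class $\mathfrak c$, the function $\psi$ is a polynomial in $\operatorname{tr}A$ over $\bar F$, of degree less than $d$.

We now lift this to $k$. The matrices reducing into $\mathfrak c$ have infinitely many traces. Indeed, after multiplying by $l(N)$ if necessary, one such matrix $A$ has nonzero lower-left entry, and then the matrices $AT^{Ni}$ have distinct traces.

Choose such matrices $A_1,\dots,A_d$ with distinct traces, and let $A_0$ be any matrix reducing into $\mathfrak c$. Put $t_i=\operatorname{tr}A_i$, and consider the determinant with rows

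$$\big(1,\ t_i,\ \dots,\ t_i^{d-1},\ \chi(A_i)\big),\qquad0\le i\le d.$$

By $(*)$, it lies in every maximal ideal of $R$, so it is zero. Hence $\chi(A_0)=P_{\mathfrak c}(t_0)$, where $P_{\mathfrak c}$ is the polynomial of degree less than $d$ interpolating the values $\chi(A_i)$ at $t_1,\dots,t_d$. This proves (1).

Suppose that $\rho(T)^N=1$. Then Lemma 5.1(a) gives $\Gamma(N)\subset\Delta$ for every $\mathfrak m$. Hence $\chi(h)=d$ for all $h\in\Gamma(N)$. By Clifford's theorem, the direct sum of the composition factors of $\rho$ is semisimple as a representation of $\Gamma(N)$. It has the character of a trivial representation, so in characteristic zero it is trivial. This proves (2).

If $\rho$ is unitary, then $\rho$ is semisimple and $\rho(T)$ is diagonalizable. The last assertion follows. ∎

**Proof of Theorem A.** Locally conjugate matrices have equal traces. In characteristic zero the theorem therefore follows from Theorem C(1).

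Suppose that $\operatorname{char}k=p$ and $\operatorname{tr}A\equiv2\pmod p$. Let $R$ be admissible, let $\mathfrak m$ be any maximal ideal, and put $\psi=\chi\bmod\mathfrak m$. By Propositions 4.1(b) and 5.3, there are $e,n\geq1$ such that

$$\psi(gh)=\psi(g)\qquad\text{for all }g\in\Gamma(p^e),\ h\in\Gamma(n).$$

The matrix $A$ is unipotent modulo $p$, so $A^q\in\Gamma(p^e)$ for some power $q$ of $p$. Since $\Gamma$ surjects onto $SL_2(\mathbb Z/n)$, we may conjugate $B$ in $\Gamma$ so that $B\equiv A\pmod n$. Then $B^q\in A^q\Gamma(n)$, and

$$\psi(A)^q=\psi(A^q)=\psi(B^q)=\psi(B)^q.$$

Hence $\psi(A)=\psi(B)$. This holds for every $\mathfrak m$, so $\chi(A)=\chi(B)$. ∎

## 7. Proof of Corollary B

Locally conjugate matrices that are not conjugate go back to Stebe [Ste]. The following family is a variant of Funar's examples [Fu], and we verify its properties directly. Put

$$A(x,y)=l(y)u(x)=\begin{pmatrix}1&x\\y&1+xy\end{pmatrix}.$$

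Let $E$ be a product of $r$ distinct primes congruent to 1 modulo 4. Let $\kappa=1$ if $\operatorname{char}k=0$, and $\kappa=p$ if $\operatorname{char}k=p$. For each of the $2^r$ positive divisors $a$ of $E$, set

$$b=2E/a,\qquad A_a=A(\kappa a^2,\kappa b^2).$$

All these matrices have trace $2+4\kappa^2E^2$. The example in the introduction is the case $E=5$, $\kappa=1$.

**The matrices are locally conjugate.** Conjugation by $\operatorname{diag}(s,s^{-1})$ sends $A(x,y)$ to $A(s^2x,s^{-2}y)$. Conjugation by $w$ sends it to $u(-y)l(-x)$, which is conjugate to $l(-x)u(-y)=A(-y,-x)$.

Fix a prime $\ell$ and work in $SL_2(\mathbb Z_\ell)$, starting from $A_1=A(\kappa,\kappa a^2b^2)$.

- If $\ell\nmid a$, take $s=a$ to obtain $A_a$.
- If $\ell\mid a$, then $b$ is a unit and $\mathbb Z_\ell$ contains a square root $i$ of $-1$. First pass to $A(-\kappa a^2b^2,-\kappa)$, and then take $s=i/b$ to obtain $A_a$.

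The Chinese remainder theorem gives local conjugacy.

**The fundamental groups are distinct.** For $A\in\Gamma$, put

$$\nu(A)=\min_{0\ne v\in\mathbb Z^2}|\det(v,Av)|.$$

This number is unchanged by inverting $A$ or by conjugating it in $GL_2(\mathbb Z)$. We claim that $\nu(A(x,y))=\min(x,y)$ for $x,y>0$.

For $v=(X,Y)$, the determinant is

$$f(X,Y)=yX^2+xY(yX-Y)=yX(X+xY)-xY^2.$$

It takes the values $y$ and $-x$ on the basis vectors. It is invariant under $v\mapsto-v$ and under the involutions

$$(X,Y)\mapsto(X,\ yX-Y),\qquad(X,Y)\mapsto(-X-xY,\ Y).$$

Among the nonzero vectors with a given value of $f$, choose one minimizing $|X|+|Y|$, with $Y\ge0$.

- If $XY=0$, then $|f|\ge\min(x,y)$.
- If $X,Y>0$, minimality gives $|yX-Y|\ge Y$. This forces $yX-Y>0$, so $f\ge y$.
- If $X<0<Y$, minimality gives $|X+xY|\ge|X|$. This forces $X+xY>0$, so $f\le-x$.

The claim follows, and so $\nu(A_a)=\kappa\min(a,b)^2$. This determines $a$, because $ab=2E$, $a$ is odd and $b$ is even.

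Now let $Y_a=M_{A_a}\times(S^1)^{n-3}$. This is a closed connected oriented aspherical $n$-manifold, with fundamental group

$$(\mathbb Z^2\rtimes_{A_a}\mathbb Z)\times\mathbb Z^{n-3}.$$

Since $A_a$ is hyperbolic, the quotient of this group by its centre is $\mathbb Z^2\rtimes_{A_a}\mathbb Z$. In that quotient, $\mathbb Z^2$ is the kernel of the map to the torsion-free abelianization. Thus $\pi_1(Y_a)$ determines $A_a$ up to inversion and conjugacy in $GL_2(\mathbb Z)$. It therefore determines $\nu(A_a)$, and hence $a$.

**The invariants agree.** If $Z$ is an $n$-dimensional TQFT over $k$, then $Z(-\times(S^1)^{n-3})$ is a 3-dimensional TQFT over $k$. By Theorem A, $Z(Y_a)$ is independent of $a$. The $Y_a$ are distinct endomorphisms of the empty manifold, so $Z$ is not faithful. ∎

**Scope.** These results concern functors from the whole oriented bordism category to ordinary vector spaces. They make no claim about theories defined only on a restricted class of bordisms, or about theories valued in super vector spaces. I do not know whether the trace hypothesis in Theorem A can be dropped in positive characteristic.

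## References

[At] M. Atiyah, *Topological quantum field theories*, Publ. Math. IHÉS 68 (1988), 175–186.

[Ba] P. Bantay, *The kernel of the modular representation and the Galois action in RCFT*, Comm. Math. Phys. 233 (2003), 423–438.

[BDSV] B. Bartlett, C. Douglas, C. Schommer-Pries, J. Vicary, *Modular categories as representations of the 3-dimensional bordism 2-category*, arXiv:1509.06811.

[Be] F. R. Beyl, *The Schur multiplicator of $SL(2,\mathbb Z/m\mathbb Z)$ and the congruence subgroup property*, Math. Z. 191 (1986), 23–42.

[Br] M. Bridson, *Semisimple actions of mapping class groups on CAT(0) spaces*, in Geometry of Riemann Surfaces, LMS Lecture Note Ser. 368 (2010).

[Bu] J. O. Button, *Aspects of non positive curvature for linear groups with no infinite order unipotents*, Groups Geom. Dyn. 13 (2019).

[CDT] F. Calegari, V. Dimitrov, Y. Tang, *The unbounded denominators conjecture*, J. Amer. Math. Soc. 38 (2025).

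[CFW] D. Calegari, M. Freedman, K. Walker, *Positivity of the universal pairing in 3 dimensions*, J. Amer. Math. Soc. 23 (2010), 107–188.

[DKNP] D. Đorđević, D. Kosanović, J. Nikolić, Z. Petrić, *Restricted (2+1)-TQFTs supported by thickened and solid tori*, arXiv:2505.21373.

[DLN] C. Dong, X. Lin, S.-H. Ng, *Congruence property in conformal field theory*, Algebra Number Theory 9 (2015), 2121–2166.

[FKN+] M. Freedman, A. Kitaev, C. Nayak, J. Slingerland, K. Walker, Z. Wang, *Universal manifold pairings and positivity*, Geom. Topol. 9 (2005).

[Fu] L. Funar, *Torus bundles not distinguished by TQFT invariants*, with an appendix joint with A. Rapinchuk, Geom. Topol. 17 (2013), 2289–2344.

[Gi] P. Gilmer, *Quantum invariants of periodic three-manifolds*, arXiv:math/9902122.

[GPT] S. Gajović, Z. Petrić, S. Telebaković Onić, *A faithful 2-dimensional TQFT*, Homology Homotopy Appl. 22 (2020).

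[GR] B. Gripaios, O. Randal-Williams, *TQFTs do not detect the Milnor sphere*, arXiv:2601.20828.

[Ko] M. Korkmaz, *Low-dimensional homology groups of mapping class groups: a survey*, Turkish J. Math. 26 (2002), 101–114.

[KT] M. Kreck, P. Teichner, *Positivity of topological field theories in dimension at least 5*, J. Topol. 1 (2008), 663–670.

[La] M. Lackenby, *Surfaces, surgery and unknotting operations*, Math. Ann. 308 (1997), 615–632.

[Li] G. Lim, *All once-extended 3D TQFTs are Reshetikhin–Turaev theories*, arXiv:2608.26068.

[Me] J. Mennicke, *On Ihara's modular group*, Invent. Math. 4 (1967), 202–228.

[No] K. Novey, *Failure of ordinary TQFTs to distinguish homotopy type*, arXiv:2610.05480.

[NS] S.-H. Ng, P. Schauenburg, *Congruence subgroups and generalized Frobenius–Schur indicators*, Comm. Math. Phys. 300 (2010), 1–46.

[Re] D. Reutter, *Semisimple four-dimensional topological field theories cannot detect exotic smooth structure*, J. Topol. 16 (2023).

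[RS] D. Reutter, C. Schommer-Pries, *Semisimple field theories detect stable diffeomorphism*, arXiv:2206.10031.

[Se] J.-P. Serre, *Le problème des groupes de congruence pour $SL_2$*, Ann. of Math. 92 (1970), 489–527.

[Sta] M. Stay, *Compact closed bicategories*, Theory Appl. Categ. 31 (2016), 755–798.

[Ste] P. Stebe, *Conjugacy separability of groups of integer matrices*, Proc. Amer. Math. Soc. 32 (1972), 1–7.

[Wo] K. Wohlfahrt, *An extension of F. Klein's level concept*, Illinois J. Math. 8 (1964), 529–535.
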